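\documentclass[12pt,reqno,oneside]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\newcommand{\mm}{\mathfrak m}
\newcommand{\nn}{\mathfrak n}
\newcommand{\pp}{\mathfrak p}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Mcc}{\mathcal{M}}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\chara}{char}
\DeclareMathOperator{\st}{star}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\gr}{gr}

\newtheorem{thm}{\bf Theorem}[section]
\newtheorem{lem}[thm]{\bf Lemma}
\newtheorem{cor}[thm]{\bf Corollary}
\newtheorem{prop}[thm]{\bf Proposition}
\newtheorem{quest}[thm]{\bf Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{\bf Definition}
\newtheorem{ex}[thm]{\bf Example}
\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
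\newtheorem*{conj*}{Conjecture}
\renewcommand{\labelenumi}{(\roman{enumi})}

\title[Degenerations to toric face rings]{Gr\"obner degenerations to toric face rings and rational singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the conjecture of Constantinescu, De Negri and Varbaro that a nonsingular projective variety with a squarefree initial ideal is arithmetically Cohen-Macaulay with negative $a$-invariant. The field, the dimension and the monomial order are arbitrary. The result extends to graded domains with pseudo-rational punctured spectrum that degenerate to a seminormal toric face ring, assumed $F$-pure in positive characteristic. We also show that a squarefree initial ideal of a normal variety defines a simply connected complex, and that of a smooth surface a collapsible one.
\end{abstract}

\maketitle

\section{Introduction}
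\label{intro}

A Gr\"obner degeneration replaces a projective variety by a scheme defined by monomials. When the monomials are squarefree, this scheme is described by a simplicial complex, and the complex retains much information about the variety. Grassmannians, determinantal varieties and rational normal scrolls have such degenerations. It is natural to ask which other varieties do.

Let $k$ be a field, $S$ a standard graded polynomial ring over $k$ with a monomial order, and $I\subset S$ a homogeneous prime ideal. Put $R=S/I$ and $Y=\Proj R$, assumed non-empty. Suppose that the initial ideal $\ini(I)$ is the Stanley-Reisner ideal of a simplicial complex $\Delta$, called the {\em initial complex}.

A.~Conca and M.~Varbaro \cite{CV} proved that the local cohomology modules of $R$ and $k[\Delta]$ have the same Hilbert functions. Soon afterwards A.~Constantinescu, E.~De Negri and Varbaro proposed that smoothness restricts these modules severely.

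\begin{conj*}[\cite{CDV}]
If $Y$ is nonsingular, then $R$ is Cohen-Macaulay with negative $a$-invariant. Equivalently, $\Delta$ is Cohen-Macaulay and acyclic over $k$.
\end{conj*}

They verified it for degree reverse lexicographic orders, for elliptic curves over real number fields, for boundaries of cross-polytopes and for leafless graphs. H.~Huang, Y.~Tarasova, Varbaro and E.~Witt \cite{HTVW} settled the case of curves. A.~De Stefani, L.~Ma and Varbaro \cite{DMV} proved that in positive characteristic a homogeneous ideal with a squarefree initial ideal defines an $F$-anti-nilpotent ring. We are not aware of an earlier proof of the conjecture for arbitrary orders in any dimension greater than one.

Our starting point is D.~H.~Nguyen's computation \cite{Ng} of the local cohomology of seminormal toric face rings, which extends formulas of Hochster, of Bruns, Li and R\"omer \cite{BLR}, and of Ichim and R\"omer \cite{IR}. It represents every multihomogeneous class by a cellular cocycle multiplied by a single Laurent monomial. We draw two conclusions from this. Such a cocycle lifts to every infinitesimal thickening, and a class of degree zero has weight zero for the torus that performs the degeneration. We then transport classes of weight zero through a chain of quotients by that torus, starting at $Y$ and ending at a point. The chain is an instance of variation of GIT quotients \cite{Th} and of W{\l}odarczyk's birational cobordisms \cite{Wl}. Invariant cohomology along such chains is also the subject of Teleman's quantization theorem \cite{Te}, which we do not need.

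Section \ref{background} fixes the notation and recalls the results of \cite{Ng}. Call a toric face ring {\em admissible} if it is seminormal and, in positive characteristic, $F$-pure. Every Stanley-Reisner ring is admissible. In Section \ref{lc} we follow local cohomology along a degeneration to an admissible ring. In Section \ref{model} we show that the higher cohomology of $\Oc_Y$ dies on a birational model, whatever the singularities of $Y$. The main theorem, which contains the conjecture, is deduced in Section \ref{cm}.

\begin{thm*}
Let $R$ be a graded domain of positive dimension that degenerates to an admissible toric face ring, and let $V$ be its punctured spectrum.
\begin{enumerate}
\item If $V$ is normal, then $R$ is normal and $\depth R\ge\min\{3,\dim R\}$.
\item If $V$ is pseudo-rational, for instance regular, then $R$ is Cohen-Macaulay with negative $a$-invariant.
\item If $V$ has rational singularities in characteristic zero, or is $F$-rational in positive characteristic, then the same holds for $R$.
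\end{enumerate}
\end{thm*}

In the last section we cut the initial complex by half spaces. The resulting toric face rings are no longer Stanley-Reisner rings, and they yield restrictions on $\Delta$ beyond those of the conjecture. If $Y$ is normal, then $\Delta$ is simply connected. If $Y$ is smooth, then the restriction of $\Delta$ to the $j$ smallest variables is acyclic for every $j\ge1$.

\section{Preliminaries}
\label{background}

The field $k$ is arbitrary unless stated otherwise. A {\em graded ring} is a finitely generated $\N$-graded $k$-algebra with degree zero part $k$. Its graded maximal ideal is denoted by $\mm$. The $a$-invariant of $R$ is the top degree of $H^{\dim R}_\mm(R)$. A {\em variety} is an integral separated scheme of finite type over $k$.

Let $\Sigma$ be a rational pointed fan in $\R^d$. A {\em monoidal complex} $\Mcc$ on $\Sigma$ consists of affine monoids $M_C\subseteq\Z^d$, for $C\in\Sigma$, such that $\R_+M_C=C$ and $M_D=M_C\cap D$ for each face $D$ of $C$. The {\em toric face ring} $B=k[\Mcc]$ has a basis of monomials $X^a$, with $a\in|\Mcc|=\bigcup_CM_C$. The product $X^aX^b$ is $X^{a+b}$ if $a$ and $b$ lie in a common cone, and zero otherwise. The ring $B$ is reduced and $\Z^d$-graded. It is seminormal exactly when all $M_C$ are, and then $M_C$ contains every element of $\Z M_C$ in the relative interior of $C$; see \cite[Sections 2 and 3]{Ng}.

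Let $\Gamma_\Sigma$ be the cell complex cut out by $\Sigma$ on the unit sphere. Let $B_C$ be the localization of $B$ at the monomials of $M_C$. An incidence function on $\Gamma_\Sigma$ turns the modules
\[
L^i(B)=\bigoplus_{C\in\Sigma,\ \dim C=i}B_C
\]
into a complex with cohomology $H^i_\mm(B)$, by \cite[Theorem 4.2]{IR}. For $a\in\Z^d$ put
\[
\st(a)=\{C\in\Sigma: a\in \Z M_C\cap C\}.
\]
This set is closed under passing to larger cones. For $C\in\st(a)$ the Laurent monomial $X^{-a}$ is a unit of $B_C$. These elements span a subcomplex $K^\bullet(a)$ of $L^\bullet(B)$, which up to isomorphism depends only on $\st(a)$.

\begin{thm}[\cite{Ng}, Theorem 4.5]
\label{formula}
If $B$ is seminormal, then the inclusion of $K^\bullet(a)$ induces isomorphisms $H^i(K^\bullet(a))\cong H^i_\mm(B)_{-a}$. In particular $H^i_\mm(B)_{-a}=0$ if $\st(a)$ is empty, and the component of multidegree zero is $\widetilde H^{i-1}(\Gamma_\Sigma;k)$.
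\end{thm}

\begin{thm}[\cite{Ng}, Theorem 6.3]
\label{fpure}
Let $B$ be seminormal and $\chara k=p>0$. Then $B$ is $F$-pure if and only if the finite group $(\Z M_C\cap\R D)/\Z M_D$ has order prime to $p$ for every maximal cone $C$ and every face $D$ of $C$.
\end{thm}

Thus $B$ is admissible over every field if $M_C=C\cap\Z^d$ for all $C$. This case includes the Stanley-Reisner rings.

\begin{lem}
\label{multiple}
If $B$ is admissible and $\st(a)\neq\emptyset$, then $Na\in|\Mcc|$ for some positive integer $N$ that is invertible in $k$.
\end{lem}
\begin{proof}
Take a maximal cone $C\in\st(a)$, and let $D$ be the face of $C$ with $a$ in its relative interior. Let $N$ be the order of $(\Z M_C\cap\R D)/\Z M_D$. It is invertible in $k$ by Theorem \ref{fpure}. The element $Na$ lies in $\Z M_D$ and in the relative interior of $D$, hence in $M_D$.
\end{proof}

A {\em filtration} of a graded ring $R$ is an ascending chain $(F_j)_{j\in\Z}$ of graded subspaces with $1\in F_0$ and $F_iF_j\subseteq F_{i+j}$. We require that for each $\ell$ the space $F_j\cap R_\ell$ is zero for $j\ll0$ and is $R_\ell$ for $j\gg0$. The ring $\gr R=\bigoplus_jF_j/F_{j-1}$ is bigraded by the {\em degree} $\ell$ and the {\em weight} $j$.

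\begin{defn}
We say that $R$ {\em degenerates to} $B=k[\Mcc]$ if for some filtration there is a $k$-algebra isomorphism $\gr R\cong B$ under which all monomials $X^a$ are bihomogeneous.
\end{defn}

In this situation choose non-zero generators $a_1,\dots,a_n$ of $|\Mcc|$. Let $(e_i,w_i)$ be the bidegree of $X^{a_i}$, so that $e_i>0$, and lift $X^{a_i}$ to $x_i\in F_{w_i}\cap R_{e_i}$. Induction on $j$ in each degree shows that $F_j$ is spanned by the monomials in the $x_i$ of weight at most $j$. So $R=S/I$ for a positively graded polynomial ring $S$, and the ideal $\ini_w(I)$ of forms of highest weight defines $B$. Conversely, every such presentation gives a degeneration. A monomial order can be represented on $I$ by a weight vector \cite[Proposition 1.11]{St}. Hence $S/I$ degenerates to $k[\Delta]$ whenever $\Delta$ is an initial complex of $I$.

We call $w_i/e_i$ the {\em slope} of the $i$-th generator.

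\begin{lem}
\label{generic}
If $R$ degenerates to $B$, then the filtration can be chosen so that generators $a_i$ of equal slope are positive multiples of each other.
\end{lem}
\begin{proof}
Choose an integral linear form $v$ on $\R^d$ that separates the distinct points among the $a_i/e_i$. Put $u=(v(a_1),\dots,v(a_n))$ and $w'=Nw+u$ with $N\gg0$. The ideal $\ini_w(I)$ is homogeneous for $u$, because $B$ is $\Z^d$-graded. By \cite[Proposition 1.13]{St} we get $\ini_{w'}(I)=\ini_u(\ini_w(I))=\ini_w(I)$; the signs of the weights do not matter, as $I$ is homogeneous. For large $N$, the equality $w'_i/e_i=w'_j/e_j$ forces $v(a_i/e_i)=v(a_j/e_j)$, and so $a_i/e_i=a_j/e_j$.
\end{proof}

The {\em Rees algebra} of the filtration is
\[
A=\bigoplus_{j\in\Z}F_jt^j=k[t,z_1,\dots,z_n]\subseteq R[t,t^{-1}],\qquad z_i=x_it^{w_i}.
\]
Here $t$ has bidegree $(0,1)$ and $z_i$ has bidegree $(e_i,w_i)$. We have
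\[
A/tA=B,\qquad A/(t-1)A=R,\qquad A_t=R[t,t^{-1}].
\]
Put $\nn=(z_1,\dots,z_n)$. This is the irrelevant ideal of $A$ for the grading by degree, and $A_0=k[t]$. Therefore the degree $\ell$ part $H^i_\nn(A)_\ell$ is a finitely generated $k[t]$-module, graded by weight.

A variety $V$ is {\em pseudo-rational} \cite{LT} if it is normal and Cohen-Macaulay, and the trace $f_*\omega_{V'}\to\omega_V$ is an isomorphism for every proper birational $f\colon V'\to V$ with $V'$ normal. Regular varieties and varieties with rational singularities in characteristic zero are pseudo-rational \cite{LT}. So are $F$-rational varieties \cite{Sm}. The splitting argument in the next proof is known; see Kov\'acs \cite{Ko}.

\begin{lem}
\label{injective}
Let $q\colon V\to Y$ be a dominant morphism of varieties, with $V$ pseudo-rational and $q^*\colon H^i(Y,\Oc_Y)\to H^i(V,\Oc_V)$ injective. Then $\pi^*\colon H^i(Y,\Oc_Y)\to H^i(Y',\Oc_{Y'})$ is injective for every proper birational morphism of varieties $\pi\colon Y'\to Y$.
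\end{lem}
\begin{proof}
Let $V'$ be the normalization of the closure in $V\times_YY'$ of the graph of $V\dashrightarrow Y'$. Then $f\colon V'\to V$ is proper and birational. With $\delta=\dim V$, the composition
\[
f_*\omega_{V'}[\delta]\to Rf_*\omega^\bullet_{V'}\to\omega^\bullet_V=\omega_V[\delta]
\]
is an isomorphism. So the second map has a section. By Grothendieck duality, $\Oc_V\to Rf_*\Oc_{V'}$ has a left inverse. Hence $f^*q^*$ is injective on $H^i$, and it factors through $\pi^*$.
\end{proof}

\section{Local cohomology along a degeneration}
\label{lc}

The first result says that admissible toric face rings have liftable local cohomology in the sense of Koll\'ar and Kov\'acs \cite{KK}. This property is known for $F$-pure and for Du Bois rings; see \cite{KK} and \cite{MSS}. Theorem \ref{formula} gives a direct proof in all characteristics.

\begin{lem}
\label{lift}
Let $B$ be admissible, and let $B'\to B$ be a surjection of Noetherian $k$-algebras with nilpotent kernel. Let $\mm'$ be the preimage of $\mm$. Then $H^i_{\mm'}(B')\to H^i_\mm(B)$ is surjective for all $i$.
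\end{lem}
\begin{proof}
Identify the topological spaces $\Spec B'$ and $\Spec B$. For each $C$, the set $\Spec B_C$ is a principal open subset. Let $B'_C$ be the corresponding localization of $B'$. The incidence function gives a complex $L^\bullet(B')$ of flat $B'$-modules with terms $\bigoplus_{\dim C=i}B'_C$, and $L^\bullet(B')\otimes_{B'}B=L^\bullet(B)$.

This complex computes local cohomology at $\mm'$, by the argument of \cite[Theorem 6.2.5]{BH}, which we recall. For a prime $\pp$ there is a cone $D$ such that the monomials outside $\pp$ are those of $M_D$. Then $\pp\in\Spec B_C$ if and only if $C\subseteq D$. In particular the open sets attached to the rays cover the complement of $\mm'$. So $H^0(L^\bullet(B')\otimes G)=H^0_{\mm'}(G)$ for every module $G$. If $G$ is the injective hull of $B'/\pp$, then $L^\bullet(B')\otimes G$ is the augmented cochain complex of the closed cell of $D$, with coefficients in $G$. It has no cohomology in positive degrees. Thus the two $\delta$-functors agree.

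By Theorem \ref{formula} it is enough to lift a cocycle $(c_CX^{-a})_C$ of $K^i(a)$, where $c_C\in k$ and $\st(a)\neq\emptyset$. Choose $N$ as in Lemma \ref{multiple}, and lift $X^{Na}$ to $f\in B'$. For $C\in\st(a)$ we have $Na\in M_C$, so $f$ is a unit in $B'_C$. Since $N$ is invertible and the kernel of $B'_C\to B_C$ is nilpotent, there is a unique $g_C\in B'_C$ that lifts $X^{-a}$ and satisfies $g_C^N=f^{-1}$. By uniqueness, $g_C$ restricts to $g_D$ whenever $C\subseteq D$. Hence $(c_Cg_C)_C$ is a cocycle of $L^\bullet(B')$, and it lifts the given one.
\end{proof}

For Stanley-Reisner rings, part (i) below is the theorem of Conca and Varbaro \cite{CV}. Its deduction from liftability follows \cite{CV} and \cite{KK}.

\begin{prop}
\label{basechange}
Assume that $R$ degenerates to an admissible ring $B$. For all $i$ and $\ell$ the following hold.
\begin{enumerate}
\item $H^i_\nn(A)_\ell$ is free over $k[t]$, and $\dim_kH^i_\mm(R)_\ell=\dim_kH^i_\mm(B)_\ell$.
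\item $H^i_\mm(R)_\ell=0$ if $\ell>0$. Setting $t=1$ gives an isomorphism
\[
H^i_\nn(A)_{(0,0)}\cong H^i_\mm(R)_0,
\]
and this space has the same dimension as $\widetilde H^{i-1}(\Gamma_\Sigma;k)$.
\item If $H^i_\mm(R)$ has finite length, then it is concentrated in degree zero.
\item If $\chara k=p>0$, then Frobenius acts injectively on $H^i_\mm(R)$.
\end{enumerate}
\end{prop}
\begin{proof}
(i) Let $\partial_s\colon H^i_\nn(A/t^sA)\to H^{i+1}_\nn(A)$ be the connecting map for multiplication by $t^s$ on $A$. By Lemma \ref{lift}, a class $\eta\in H^i_\mm(B)_\ell$ lifts to some $\eta_s\in H^i_\nn(A/t^sA)_\ell$ for every $s$. Then $\partial_1(\eta)=t^{s-1}\partial_s(\eta_s)$. A finitely generated graded $k[t]$-module has no non-zero element divisible by all powers of $t$. So $\partial_1=0$.

It follows that $t$ acts injectively on all $H^i_\nn(A)$, with cokernel $H^i_\mm(B)$. Hence $H^i_\nn(A)_\ell$ is free of rank $\dim_kH^i_\mm(B)_\ell$. Then $t-1$ also acts injectively on all these modules, with cokernel $H^i_\mm(R)$.

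(ii) Suppose that $\st(a)\ne\emptyset$ and $a\neq0$. A positive multiple of $a$ is a non-zero element of $|\Mcc|$, so $X^{-a}$ has negative degree. By Theorem \ref{formula}, $H^i_\mm(B)$ vanishes in positive degrees, and its part of degree zero is $H^i(K^\bullet(0))$. The cochains of $K^\bullet(0)$ are constants, which have weight zero. So the free module $H^i_\nn(A)_0$ has a basis of bidegree $(0,0)$, and (ii) follows.

(iii) By (i), $H^i_\mm(B)$ has finite length. Suppose that $H^i_\mm(B)_{-a}\ne0$ for some $a\neq0$, and choose $N$ as in Lemma \ref{multiple}. For every cone $C$ containing $a$ we have $Na\in M_C$. Therefore $\st((1+sN)a)=\st(a)$ for all $s\in\N$. By Theorem \ref{formula}, infinitely many components of $H^i_\mm(B)$ are non-zero, a contradiction. Now apply (i) again.

(iv) Write a non-zero element of $H^i_\nn(A)_\ell$ as $t^s\eta$, with $\eta$ non-zero modulo $t$. Since $B$ is $F$-pure, the Frobenius image $F(\eta)$ is non-zero modulo $t$. So $F(t^s\eta)=t^{ps}F(\eta)\neq0$ by (i). The claim follows because $H^i_\nn(A)_t=H^i_\mm(R)[t,t^{-1}]$.
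\end{proof}

\section{Vanishing on a birational model}
\label{model}

In this section $R$ is a graded domain of positive dimension that degenerates to $B$. Put
\[
Y=\Proj R,\qquad V=\Spec R\setminus\{\mm\},\qquad W=\Spec A\setminus\Spec A/\nn.
\]
The bigrading defines an action of $\Gm^2$ on $\Spec A$. Let $s_0<\dots<s_m$ be the distinct slopes of the generators. For a rational number $r\ge s_0$ define
\[
A^{(r)}=\bigoplus_{\ell\ge0,\ r\ell\in\Z}A_{(\ell,r\ell)},\qquad Y_r=\Proj A^{(r)}.
\]
By Gordan's lemma, $A^{(r)}$ is generated by finitely many monomials in $t,z_1,\dots,z_n$. So $Y_r$ is a projective variety. Let $W_r\subseteq W$ be the union of the principal open sets $D(f)$ of $\Spec A$, for homogeneous $f\in A^{(r)}$ of positive degree.

\begin{lem}
\label{quotients}
\begin{enumerate}
\item There is a dominant affine morphism $q_r\colon W_r\to Y_r$ such that $q_r^*$ identifies $H^i(Y_r,\Oc)$ with $H^i(W_r,\Oc)_{(0,0)}$.
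\item If $s_j<r<s_{j+1}$, then $W_r\subseteq W_{s_j}\cap W_{s_{j+1}}$. If $r>s_m$, then $W_r\subseteq W_{s_m}$. Each such inclusion $W_r\subseteq W_s$ induces a morphism $Y_r\to Y_s$ that commutes with $q_r$ and $q_s$.
\item If $r>s_m$, then $W_r=W\cap D(t)=V\times\Gm$ and $Y_r=Y$.
\item If the filtration is chosen as in Lemma \ref{generic}, then $Y_{s_0}=\Spec k$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) For $f$ as above, $(A_f)_{(0,0)}$ is the coordinate ring of $D_+(f)\subseteq Y_r$. So the inclusions $(A_f)_{(0,0)}\subseteq A_f$ glue to a good quotient $q_r$ for the action of $\Gm^2$. The claim about cohomology follows by taking the part of bidegree $(0,0)$ in a \v{C}ech complex.

(ii) It suffices to use monomials $f$ in the definition of $W_r$. Hence a point lies in $W_r$ if and only if the following two conditions hold at that point:
\begin{itemize}
\item some $z_i$ of slope at most $r$ is non-zero;
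\item either $t$ or some $z_i$ of slope at least $r$ is non-zero.
\end{itemize}
The inclusions follow. The invariant morphism $W_r\to W_s\to Y_s$ factors through $q_r$, since a good quotient is categorical.

(iii) The first claim follows from the two conditions. For $r>s_m$ we have $A_{(\ell,r\ell)}=R_\ell t^{r\ell}$, so $A^{(r)}$ is a Veronese subring of $R$.

(iv) The ring $A^{(s_0)}$ is generated by the $z_i$ of slope $s_0$, and it meets $tA$ in zero. So it is isomorphic to the subalgebra of $B$ generated by the corresponding $X^{a_i}$. These $a_i$ lie on one half line. Thus $A^{(s_0)}$ is a non-trivial subalgebra, generated by monomials, of a polynomial ring in one variable. Its $\Proj$ is $\Spec k$.
\end{proof}

\begin{thm}
\label{vanishing}
Let $R$ be a graded domain of positive dimension that degenerates to an admissible toric face ring. Then $H^0(Y,\Oc_Y)=k$, and there is a projective birational morphism of varieties $\pi\colon Y'\to Y$ such that
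\[
\pi^*\colon H^i(Y,\Oc_Y)\to H^i(Y',\Oc_{Y'})
\]
is the zero map for all $i>0$.
\end{thm}
\begin{proof}
Choose the filtration as in Lemma \ref{generic}, and choose rational numbers
\[
s_0<r_0<s_1<r_1<\dots<s_m<r_m.
\]
Lemma \ref{quotients} gives a chain of morphisms
\[
\Spec k=Y_{s_0}\leftarrow Y_{r_0}\rightarrow Y_{s_1}\leftarrow Y_{r_1}\rightarrow\cdots\rightarrow Y_{s_m}\leftarrow Y_{r_m}=Y.
\]
Inside the fraction field of $A$, the function field of each member consists of quotients of elements of equal bidegree. So it is a subfield of $k(Y)$, and the morphisms of the chain correspond to inclusions of these subfields. In particular we have rational maps $Y\dashrightarrow Y_{r_j}$.

Let $Y'$ be the closure of their joint graph in $Y\times Y_{r_0}\times\dots\times Y_{r_{m-1}}$. It has projections $\pi_j\colon Y'\to Y_{r_j}$, and $\pi=\pi_m$ is projective and birational. For $1\le j\le m$, the two morphisms $Y'\to Y_{s_j}$ obtained from $\pi_{j-1}$ and $\pi_j$ agree at the generic point. Hence they are equal.

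Let $i\ge0$ and $\eta\in H^i(Y,\Oc_Y)$. We claim that $\eta$ is the restriction to $W_{r_m}$ of a class $c\in H^i(W,\Oc)_{(0,0)}$. In bidegree $(0,0)$ this restriction is given by setting $t=1$. For $i>0$ it is the map $H^{i+1}_\nn(A)_{(0,0)}\to H^{i+1}_\mm(R)_0$, which is surjective by Proposition \ref{basechange}(ii). For $i=0$ the source and the target are extensions of $H^1_\nn(A)_{(0,0)}$ and $H^1_\mm(R)_0$ by the constants, and the same argument applies.

By Lemma \ref{quotients}(i), the restriction of $c$ to $W_r$ defines a class $c_r\in H^i(Y_r,\Oc)$ for each $r$. By Lemma \ref{quotients}(ii), $c_{r_j}$ is the pullback of $c_{s_j}$. If $j<m$, it is also the pullback of $c_{s_{j+1}}$. Therefore
\[
\pi^*\eta=\pi_m^*c_{r_m}=\pi_{m-1}^*c_{r_{m-1}}=\dots=\pi_0^*c_{r_0},
\]
and the last class is pulled back from $c_{s_0}\in H^i(\Spec k,\Oc)$. So $\pi^*\eta=0$ if $i>0$. If $i=0$, then $\pi^*\eta\in k$, and hence $\eta\in k$.
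\end{proof}

\section{Cohen-Macaulayness and rational singularities}
\label{cm}

We keep the notation $Y$ and $V$. Two standard criteria for a graded domain $R$ will be used.
\begin{itemize}
\item In characteristic zero, $R$ has rational singularities if it is normal and Cohen-Macaulay with negative $a$-invariant, and $V$ has rational singularities (Flenner \cite{Fl}, Watanabe \cite{Wa}).
\item In positive characteristic, $R$ is $F$-rational if it is Cohen-Macaulay with negative $a$-invariant, Frobenius is injective on $H^{\dim R}_\mm(R)$, and $V$ is $F$-rational (Fedder and Watanabe \cite{FW}; see also \cite[Section 7]{HH}).
\end{itemize}

\begin{thm}
\label{main}
Let $R$ be a graded domain of positive dimension that degenerates to an admissible toric face ring $B$, with fan $\Sigma$.
\begin{enumerate}
\item If $V$ is normal, then $R$ is normal, $H^1(Y,\Oc_Y)=0$, and
\[
\depth R\ge\min\{3,\dim R\}.
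\]
\item If $V$ is pseudo-rational, then $R$ and $B$ are Cohen-Macaulay with negative $a$-invariant, and $\Gamma_\Sigma$ is acyclic over $k$.
\item If $V$ has rational singularities in characteristic zero, or is $F$-rational in positive characteristic, then the same holds for $R$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $\pi\colon Y'\to Y$ be as in Theorem \ref{vanishing}. We have $H^0_\mm(R)=0$ and $H^1_\mm(R)_0=H^0(Y,\Oc_Y)/k=0$. Moreover $H^{i+1}_\mm(R)_0=H^i(Y,\Oc_Y)$ for $i>0$.

(i) By Proposition \ref{basechange}(ii), $H^1_\mm(R)$ vanishes in all non-negative degrees. So $R$ is the non-negative part of the normal graded domain $H^0(V,\Oc_V)$, and hence is normal. Then $Y$ is normal and $\pi_*\Oc_{Y'}=\Oc_Y$. By the Leray spectral sequence, $\pi^*$ is injective on $H^1$. Thus $H^1(Y,\Oc_Y)=0$.

Since $V$ satisfies $(S_2)$, every prime $\pp\neq\mm$ contained in $\mm$ satisfies
\[
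\depth R_\pp+\dim R/\pp\ge\min\{3,\dim R\}.
\]
By Grothendieck's finiteness theorem, $H^i_\mm(R)$ has finite length for $i<\min\{3,\dim R\}$. By Proposition \ref{basechange}(iii) these modules are concentrated in degree zero, where we have seen that they vanish.

(ii) The projection $V\to Y$ identifies $H^i(Y,\Oc_Y)$ with $H^i(V,\Oc_V)_0$. So Lemma \ref{injective} shows that $\pi^*$ is injective for all $i$. By Theorem \ref{vanishing}, $H^i(Y,\Oc_Y)=0$ for $i>0$. Together with Proposition \ref{basechange}(ii), this gives $H^i_\mm(R)_\ell=0$ for all $i$ and all $\ell\ge0$. In particular the $a$-invariant is negative.

As $V$ is Cohen-Macaulay and $R$ is a domain, $H^i_\mm(R)$ has finite length for $i<\dim R$. It vanishes by Proposition \ref{basechange}(iii). The statements on $B$ and $\Gamma_\Sigma$ follow from parts (i) and (ii) of that proposition.

(iii) Combine (i), (ii) and Proposition \ref{basechange}(iv) with the two criteria above.
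\end{proof}

If $R$ is standard graded, then $V$ is a $\Gm$-bundle over $Y$. So $V$ is normal or regular as soon as $Y$ is. We obtain the conjecture of \cite{CDV}.

\begin{cor}
\label{conjecture}
Let $I$ be a homogeneous prime ideal of a standard graded polynomial ring $S$ over any field $k$. Assume that $Y=\Proj S/I$ is non-empty and nonsingular, and that $I$ has initial complex $\Delta$ for some monomial order. Then $S/I$ is Cohen-Macaulay with negative $a$-invariant, and $\Delta$ is Cohen-Macaulay and acyclic over $k$. Moreover, $S/I$ has rational singularities if $\chara k=0$, and is $F$-rational if $\chara k>0$.
\end{cor}

In particular, K3 surfaces, abelian varieties of positive dimension and Calabi-Yau manifolds have no squarefree initial ideal, in any embedding and any coordinates. By Theorem \ref{main}(i), a normal projective surface with a squarefree initial ideal is arithmetically Cohen-Macaulay. Normality does not suffice for the vanishing of $H^2$.

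\begin{ex}
Let $\chara k\neq2$ and $f=x_1x_2x_3x_4+x_2^4+x_3^4+x_4^4$. For the lexicographic order we have $\ini(f)=x_1x_2x_3x_4$. The quartic surface $Y$ defined by $f$ is singular only at $(1:0:0:0)$, so it is normal. Its initial complex is the boundary of a tetrahedron, and $H^2(Y,\Oc_Y)=k$. By Theorem \ref{vanishing}, this cohomology group dies on a birational model.
\end{ex}

\section{Topology of initial complexes}
\label{topology}

Let $I\subset S=k[x_1,\dots,x_n]$ be a homogeneous prime ideal with initial complex $\Delta$, where $S$ is standard graded and $x_1>\dots>x_n$. Put $R=S/I$ and $Y=\Proj R$. Variables that lie in $\ini(I)$ can be eliminated by means of the reduced Gr\"obner basis. So we assume that $\Delta$ has the vertices $1,\dots,n$, with $n\ge1$.

Let $\Delta_j$ be the restriction of $\Delta$ to $\{j,\dots,n\}$. For $j<n$ let $\Lambda_j$ be the link of $j$ in $\Delta_j$. These are the descending links of the Morse theory of Bestvina and Brady \cite{BB}.

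We need the following forms of inversion of adjunction. Let $H$ be a Cartier divisor on a variety $Z$ over an algebraically closed field, and assume that $Z\setminus H$ is smooth.
\begin{itemize}
\item In characteristic zero, if $H$ is Du Bois, then $Z$ has rational singularities \cite[Theorem 5.1]{Sc1}.
\item In positive characteristic, if $H$ is Cohen-Macaulay and $F$-injective, then $Z$ is $F$-rational \cite[Proposition 2.13]{FW}.
\end{itemize}
Stanley-Reisner rings are $F$-pure in every positive characteristic. Hence they are Du Bois in characteristic zero, by \cite[Theorem 6.1]{Sc2}.

\begin{thm}
\label{links}
\begin{enumerate}
\item If $Y$ is normal, then every $\Lambda_j$ is non-empty and connected, and $\Delta$ is simply connected.
\item If $k$ is algebraically closed and $Y$ is smooth, then all $\Delta_j$ and all $\Lambda_j$ are acyclic over $k$. If in addition $\dim Y\le2$, then $\Delta$ is collapsible.
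\end{enumerate}
\end{thm}
\begin{proof}
Choose $w\in\Z^n$ with $\ini_w(I)=\ini(I)$ and $w_1>\dots>w_n$. We use the corresponding filtration of $R$ and the notation of Section \ref{model}. Fix $j$ and a rational number $r$ with $w_j<r<w_{j-1}$, where $w_0=\infty$. Consider the graded subring
\[
R'=\bigoplus_{\ell\ge0}\big(F_{\lfloor r\ell\rfloor}\cap R_\ell\big)\subseteq R
\]
with the induced filtration. It contains $x_n$, and $A^{(r)}$ is one of its Veronese subrings. So $\Proj R'=Y_r$.

The ring $\gr R'$ is spanned by the monomials $X^a$ of $k[\Delta]$ whose exponent lies in the half space $\sum_i(w_i-r)a_i\le0$. Let $\Sigma'$ be the fan formed by the intersections of the cones of $\Delta$ with this half space, together with their faces. Then $\gr R'$ is the toric face ring of $\Sigma'$ with monoids $C\cap\Z^n$. Thus $R'$ is finitely generated and degenerates to an admissible ring.

The complex $\Gamma_{\Sigma'}$ is homeomorphic to the part of $|\Delta|$ on which the affine function with values $w_i$ at the vertices is at most $r$. Shrinking the barycentric coordinates at the vertices $1,\dots,j-1$ to zero, and renormalizing, gives a deformation retraction of this set onto $\Delta_j$. By Proposition \ref{basechange}(ii) and Theorem \ref{vanishing} applied to $R'$, the complex $\Delta_j$ is connected and
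\begin{equation}
\label{sublevel}
\dim_k\widetilde H^i(\Delta_j;k)=\dim_kH^i(Y_r,\Oc)\qquad\text{for } i>0.
\end{equation}
Moreover, the groups on the right are annihilated by pullback along a projective birational morphism $Y'\to Y_r$.

(i) By Theorem \ref{main}(i), $R$ is normal. So $A_t$ is normal, and $A/tA$ is reduced. This implies that $A$ is normal. Indeed, if $g/t^s$ with $g\in A$ and $s>0$ is integral over $A$, then a power of $g$ lies in $tA$, and so $g\in tA$. Hence $Y_r$ is normal, and the pullback to $Y'$ is injective on $H^1$. By \eqref{sublevel}, $\widetilde H^1(\Delta_j;k)=0$ for all $j$.

For $j<n$, the complex $\Delta_j$ is the union of $\Delta_{j+1}$ and the cone over $\Lambda_j$, which meet in $\Lambda_j$. Since $\Delta_j$ is connected, $\Lambda_j$ is non-empty. The Mayer-Vietoris sequence
\[
\widetilde H_1(\Delta_j;k)\to\widetilde H_0(\Lambda_j;k)\to\widetilde H_0(\Delta_{j+1};k)
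\]
shows that $\Lambda_j$ is connected. By van Kampen's theorem, $\pi_1(\Delta_{j+1})\to\pi_1(\Delta_j)$ is surjective. As $\Delta_n$ is a point, $\Delta=\Delta_1$ is simply connected.

(ii) Let $H$ be the divisor of $t$ on $W_r$. Its complement is open in $V\times\Gm$, and hence smooth. The divisor $H$ is open in $\Spec k[\Delta]$, which is Cohen-Macaulay by Corollary \ref{conjecture}. By inversion of adjunction, $W_r$ is pseudo-rational. Lemma \ref{injective}, applied to $q_r\colon W_r\to Y_r$, shows that the pullback to $Y'$ is injective on all $H^i$. By \eqref{sublevel}, every $\Delta_j$ is acyclic over $k$. By the Mayer-Vietoris sequence, so is every $\Lambda_j$.

If $\dim Y\le2$, then $\Lambda_j$ is an acyclic complex of dimension at most one, that is, a tree. It is collapsible, so $\Delta_j$ collapses onto $\Delta_{j+1}$. Hence $\Delta$ collapses to the vertex $n$.
\end{proof}

\begin{ex}
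A triangulation of the real projective plane is Cohen-Macaulay and acyclic over $k$ if $\chara k\neq2$. It is not simply connected, so it is not the initial complex of a normal variety. A triangulation of the dunce hat is Cohen-Macaulay and contractible, but not collapsible. So it is not the initial complex of a smooth surface over an algebraically closed field.
\end{ex}

In higher dimensions, the proof of Theorem \ref{links} controls the homology of $\Delta$ only with coefficients in $k$. This leaves the following problem open.

\begin{quest}
Is every initial complex of a smooth projective variety contractible?
\end{quest}

\end{document}
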